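\documentclass[11pt]{article}

\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage{cite}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
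\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\im}{im}

\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.1em,itemsep=3pt}
\title{\bfseries A four-manifold with no Ahlfors $4$-regular\\ linearly locally contractible metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that Freedman's $E_8$ manifold admits no compatible metric that is Ahlfors $4$-regular and linearly locally contractible. This answers Question~33 of Heinonen and Semmes in the negative. The obstruction applies to a large class of four-manifolds with definite intersection form, and it shows that no branched cover from such a manifold has a linearly locally contractible pullback metric. The proof develops anti-self-dual gauge theory on a metric manifold without charts. Curvature may concentrate at points whose surrounding annuli are not uniformly simply connected. We prevent this by a compact perturbation that contracts connections toward the flat ones.
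\end{abstract}

\section{Introduction}\label{sec1}

\subsection{The metrization problem}
By a theorem of Semmes~\cite{S1996}, an orientable metric $n$-manifold that is Ahlfors $n$-regular and linearly locally contractible supports a Poincar\'e inequality. Every closed topological manifold of dimension $n\ne4$ has such a metric, because it has a Lipschitz structure~\cite{Su1979}. Donaldson and Sullivan~\cite{DS1989} showed that Lipschitz structures need not exist in dimension four. The last problem of Heinonen and Semmes~\cite[Question~33]{HS1997} asks whether the weaker structure survives; see~\cite{DPT2026} for a survey of their list.

\begin{question}\label{que1.1}
Does every closed topological $4$-manifold admit a compatible metric that is Ahlfors $4$-regular and linearly locally contractible?
\end{question}

Questions~27 and~31 of the same list point to a construction: represent the manifold as a branched cover of $\mathbb S^4$ and pull back the round metric; compare~\cite{GW2016}. In the oriented case the cover exists, by Piergallini and Zuddas~\cite{PZ2019}. Its pullback length metric is always Ahlfors $4$-regular~\cite{GW2016,Z2026}. Guo and Williams~\cite{GW2016,GW2017} and Zhong~\cite{Z2026} showed that pullback metrics can fail to be linearly locally contractible, even for self-covers of spheres. These results concern individual maps. They leave open whether a better cover, or a metric of a different origin, can always be found.

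\subsection{An obstruction from the intersection form}
Our main result excludes all such metrics at once.

\begin{theorem}\label{thm1.2}
Let $X$ be a closed connected oriented topological $4$-manifold with $H_1(X;\Z)=0$ and definite intersection form. Suppose that some $e\in H^2(X;\Z)$ with $|e\cdot e|\in\{2,3\}$ is orthogonal to every class of square $\pm1$. Then $X$ admits no compatible Ahlfors $4$-regular, linearly locally contractible metric.
\end{theorem}

Every definite unimodular form with an $E_8$ summand contains such a class. By Freedman~\cite{Fr1982}, every unimodular form is realized by a closed simply connected topological $4$-manifold.

\begin{corollary}\label{cor1.3}
The $E_8$ manifold admits no compatible Ahlfors $4$-regular, linearly locally contractible metric. Hence Question~\ref{que1.1} has a negative answer, and four is the only dimension in which this metrization problem is obstructed.
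\end{corollary}

The theorem also applies to $E_8\oplus E_8$, whose Kirby--Siebenmann invariant vanishes.

\subsection{Branched covers}
\begin{corollary}\label{cor1.4}
Let $X$ be as in Theorem~\ref{thm1.2}, and let $F\colon X\to N$ be any orientation-preserving branched cover onto a closed connected oriented Riemannian manifold. The pullback length metric of $F$ is not linearly locally contractible, and $F$ has bounded length distortion for no compatible quasiconvex, linearly locally contractible metric on $X$.
\end{corollary}

Both assertions follow from Theorem~\ref{thm1.2} and~\cite[Theorem~1.4]{Z2026}. The latter says that the pullback length metric is Ahlfors $4$-regular and is bi-Lipschitz equivalent to every quasiconvex metric for which $F$ has bounded length distortion. The cusp covers of~\cite{Z2026} become standard after a homeomorphism of the target. In Corollary~\ref{cor1.4}, neither a change of target nor a change of cover helps.

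\subsection{The two difficulties}
No smooth manifold satisfies the hypotheses of Theorem~\ref{thm1.2}, by Donaldson's theorem~\cite{D1983}. We follow the proof of Fintushel and Stern~\cite{FS1984}. On a suitable $SO(3)$-bundle, the anti-self-dual moduli space would be compact with exactly one singular point, and a parity count forbids this.

The first difficulty is that $X$ has no analytic charts. Instead, we convert local Poincar\'e duality into a homotopy formula for differential forms. Elliptic estimates, gauge fixing and an index inequality are deduced from that formula.

The second difficulty is compactness. The $E_8$ plumbing with its boundary coned off is an Ahlfors $4$-regular, linearly locally contractible homology manifold. Thus the proof must use the Euclidean neighborhoods of $X$, although the hypotheses give no quantitative control on them. A loop at distance $R$ from a point contracts in the complement of that point, but the contraction may have to reach a distance $R'$ with $R'/R$ arbitrarily small. Finite energy therefore need not make the holonomy around a concentration point trivial.

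We deal with this by changing the equation. Across a selected annulus of radius $R$, the new equation multiplies the curvature by a factor $\lambda$. The size of the perturbation does not depend on $\lambda$. We may therefore choose $\lambda$ after $R'$, and make the connection as flat as necessary on the whole region where the loop contracts. Proposition~\ref{prop7.2} is the key estimate.

\subsection{Relation to earlier work}
The closest result is the theorem of Donaldson and Sullivan~\cite{DS1989} that some $4$-manifolds have no quasiconformal atlas. From it we take the use of measurable conformal structures, connections with curvature in $L^p$ for $p$ slightly above $2$, and a parametrix for $d$ in place of the Coulomb condition. Their local analysis takes place in Euclidean charts. Our hypotheses do not provide quasisymmetric charts, even in dimension three~\cite{S1996b}.

Fundamental currents of metric manifolds were constructed by Heinonen and Sullivan~\cite{HSu2002} in a more restricted setting, and by Basso, Marti and Wenger~\cite{BMW2025} for spaces homeomorphic to smooth or Lipschitz manifolds. Our manifolds are neither, so we include a construction. Proposition~\ref{prop3.4} is a metric version of Uhlenbeck's theorem~\cite{U1982}, and Lemma~\ref{lem4.3} uses the grafting idea of Taubes~\cite{T1982}.

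In smooth gauge theory, a neck without nontrivial flat connections forces a drop in the Chern--Simons functional. This principle is used by Taubes~\cite{T1987}, Daemi~\cite{Da2020}, and Nozaki, Sato and Taniguchi~\cite{NST2024}. Their arguments use periodic ends or cylinders over smooth hypersurfaces, and Section~\ref{sec7} is our substitute for these. The proof of Lemma~\ref{lem6.3} is Kurdyka's length estimate for gradient trajectories~\cite{K1998}, applied in a blown-up metric.

\subsection{Organization}
Section~\ref{sec2} constructs the calculus of forms. Section~\ref{sec3} treats elliptic estimates and gauge fixing, Section~\ref{sec4} the index, and Section~\ref{sec5} the parity obstruction. Section~\ref{sec6} gives finite-dimensional models of almost flat connections on annuli. Section~\ref{sec7} defines the perturbed equation and proves Theorem~\ref{thm1.2}. Section~\ref{sec8} lists open questions.

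\section{Preliminaries and differential forms}\label{sec2}

\subsection{Metric conventions}
From now on $X$ is a closed connected oriented topological $4$-manifold with a compatible metric $|xy|$. We assume that $\mathcal H^4(B(x,r))\asymp r^4$ and that $B(x,r)\hookrightarrow B(x,\Lambda r)$ is null-homotopic for all small $r$. Radii are tacitly small. Constants depend only on $X$ and on the parameters indicated. A \emph{$t$-net} is a maximal $t$-separated subset. It carries a $C/t$-Lipschitz partition of unity subordinate to the balls of radius $2t$.

\subsection{Cochains of bounded complexity}
A \emph{$k$-cochain} is a function $c\colon X^{k+1}\to\R$, with the usual coboundary $\delta$. An identity holds \emph{at scale $s$} if it holds on all tuples of diameter at most $s$. Cochains act on singular simplices through their vertices. A $4$-cocycle at any scale therefore has a value $c[X]$ on finely subdivided fundamental cycles.

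We call $c$ \emph{$M$-local at $(x,t)$} if it vanishes on every tuple of diameter at most $t/M$ that is not contained in $B(x,Mt)$. We call it \emph{$M$-tame} if, in addition, it is a sum of at most $M$ products $g_0\otimes\dots\otimes g_k$ with $|g_i|\le M$ and $\Lip g_i\le M/t$.

\begin{lemma}\label{lem2.1}
For every $M\ge1$ there is $M'$ such that the following hold at every $(x,t)$ with $t<1/M'$.
\begin{enumerate}
\item An $M$-local $4$-cocycle at scale $t/M$ satisfies $|c[X]|\le M'\sup|c|$.
\item There is an $M'$-tame $4$-cocycle at scale $t/M'$ with $c[X]=1$.
\item Let $c$ be an $M$-tame $k$-cocycle at scale $t/M$, $k\le4$, with $c[X]=0$ if $k=4$. Then $c=\delta b$ at scale $t/M'$ for an $M'$-tame cochain $b$. For $k=0$ this means $c=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N$ be an $s$-net, where $s/t$ is a small constant depending on $M$. Call a tuple in $N$ \emph{short} if its diameter is at most $10s$. By induction on the number of entries, local contractibility fills each short tuple with at most six entries by a singular simplex of diameter at most $Cs$, compatibly with faces. Move the vertices of a fine fundamental cycle to nearest points of $N$, obtaining a cycle $z_N$ of short tuples. Filling prisms in the same way shows that the filling of $z_N$ represents $[X]$.

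The set $N\cap B(x,4\Lambda Mt)$ has bounded cardinality. Hence only finitely many integer matrices occur in the linear systems below. This is the source of the uniform bounds.

(i) Consider the integer $4$-chains $z$ of short tuples in $B(x,4\Lambda Mt)$ whose boundary avoids $B(x,3\Lambda Mt)$. The ball $\overline B(x,Mt)$ lies in one path component of $B(x,2\Lambda Mt)$. So the filling of $z$ has a constant local degree $m(z)\in\Z$ over it, and $c(z)=m(z)c[X]$. A truncation of $z_N$ has degree one. The group of these chains has generators with bounded coefficients, and one of them has $m(z)\ne0$. For that generator, $|c[X]|\le|c(z)|\le C\sup|c|$.

For the other parts, let $\xi_i\in N$ be independent random points whose laws are the values at $x_i$ of the partition of unity of $N$. Put
\begin{equation}\label{eq2.1}
 \begin{aligned}
 Sc(x_0,\dots,x_k)&=\mathbb E\,c(\xi_0,\dots,\xi_k),\\
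 hc(x_0,\dots,x_{k-1})&=\sum_j(-1)^j\,\mathbb E\,c(x_0,\dots,x_j,\xi_j,\dots,\xi_{k-1}).
 \end{aligned}
\end{equation}
Then $S\delta=\delta S$ and $S-1=\delta h+h\delta$. The operator $h$ preserves tameness, and $S$ turns bounded cochains on $N\cap B(x,4\Lambda Mt)$ into tame ones, with larger constants.

(ii) The integer $4$-cocycles on short tuples that are supported in $B(x,t)$ form a group with bounded generators. Composing the filling with a generator of $H^4(X,X\setminus\{x\})$ gives an element with value $1$ on $z_N$. So some generator has a nonzero integer value. Apply $S$ to it and divide by this value.

(iii) The cocycle $c$ defines a class in $H^k_c(B(x,2Mt);\R)\cong H_{4-k}(B(x,2Mt);\R)$. This class dies in $B(x,2\Lambda Mt)$. Composing a compactly supported singular primitive with the filling solves $\delta b_0=c$ on short tuples, with $b_0$ supported in $B(x,3\Lambda Mt)$. This linear system then has a bounded solution. Take $b=Sb_0-hc$.
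\end{proof}

\subsection{The fundamental cycle}
We use metric currents in the sense of Ambrosio and Kirchheim~\cite{AK2000}. If $c$ is a finite sum of products $g_0\otimes\dots\otimes g_4$ of Lipschitz functions, $T(c)$ denotes the sum of the numbers $T(g_0,\dots,g_4)$.

\begin{proposition}\label{prop2.2}
There is an integral $4$-cycle $T$ in $X$ with $\|T\|(B(x,r))\le Cr^4$ such that $T(c)=c[X]$ whenever such a sum $c$ is a cocycle at some scale.
\end{proposition}
\begin{proof}
Nagata dimension is at most Assouad dimension~\cite[Theorem~1.1]{LR2015}. So for every $t$ there is a partition of $X$ into sets of diameter at most $Ct$ such that each set of diameter at most $t$ meets at most five members. Let $\pi$ collapse each member to one of its points. Applying $\pi$ to the vertices of a fine fundamental cycle gives a cycle $z=\sum z_\sigma\sigma$ of oriented simplices. Let $1_\sigma$ be the alternating indicator cochain of $\sigma$. Then $1_\sigma\circ\pi$ is a cocycle at scale $t$, because six points at that scale never have distinct images. By Lemma~\ref{lem2.1}(i), the coefficients $z_\sigma=(1_\sigma\circ\pi)[X]$ are bounded.

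Embed $X$ isometrically in $\ell^\infty$ and span each $\sigma$ by an affine simplex. The resulting integral cycles $T_t$ lie in the compact closed convex hull of $X$, within distance $Ct$ of $X$. They have mass at most $Cr^4$ in balls of radius $r\ge t$. By the compactness and closure theorems~\cite[Theorems~5.2 and~8.5]{AK2000}, a subsequence converges to an integral cycle $T$ in $X$ with the required mass bound.

Extend $g_0,\dots,g_4$ to $\ell^\infty$ and replace them, one at a time, by their affine interpolants on the abstract complex. By Stokes' theorem, $T_t(g_0,\dots,g_4)$ changes by $O(t)$ and is alternating in all five arguments. It therefore equals $\sum_\sigma z_\sigma\det(g_i(v_j))/5!+O(t)$, where the $v_j$ are the vertices of $\sigma$. Thus, up to $O(t)$, $T_t(c)$ is the value on $z$ of the alternation of $c$. Alternation and $\pi$ are chain homotopic to the identity through small tuples, so this value is $c[X]$.
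\end{proof}

Since $T$ is rectifiable, it is a countable sum of disjoint bi-Lipschitz images of compact subsets of $\R^4$, with integer multiplicities~\cite[Theorem~4.5]{AK2000}. Differentiation in these pieces defines a measurable oriented cotangent bundle of rank four, spanned by the differentials $dg$ of Lipschitz functions. Choose a measurable inner product uniformly comparable to the norm given by the metric differential. Let $\nu$ be its volume measure, weighted by the multiplicity. Then $|dg|\le C\Lip g$ locally, $\nu\asymp\|T\|$ by~\cite[Theorem~9.5]{AK2000}, and
\[
 T(g_0,\dots,g_4)=\int g_0\,dg_1\wedge\dots\wedge dg_4,\qquad\text{where }\int\omega:=\int *\omega\,d\nu .
\]
All $L^a$ norms refer to $\nu$. A \emph{Lipschitz form} is a finite sum of forms $g_0\,dg_1\wedge\dots\wedge dg_k$. We define $d$ weakly, by integration by parts against Lipschitz forms. Since $\partial T=0$, it is given by the usual formula on Lipschitz forms.

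Sending $g_0\otimes\dots\otimes g_k$ to $g_0\,dg_1\wedge\dots\wedge dg_k$ defines a linear map $c\mapsto\omega_c$ with $\omega_{\delta c}=d\omega_c$. If $c$ vanishes on $U^{k+1}$ for an open set $U$, then its tensor vanishes over $U$, so $\omega_c=0$ on $U$.

\subsection{The homotopy formula}
\begin{proposition}\label{prop2.3}
The measure $\nu$ is Ahlfors $4$-regular. For small dyadic $t$ there are finite rank operators $P_t$ and $H_t$, of degrees $0$ and $-1$, from integrable forms to Lipschitz forms, such that
\begin{equation}\label{eq2.2}
 |P_t\omega|(x)+t^{-1}|H_t\omega|(x)\le Ct^{-4}\int_{B(x,Ct)}|\omega|\,d\nu .
\end{equation}
Put $Q_t=\sum_{s\le t}H_s$. If $\omega\in L^a$ and $d\omega\in L^b$ with $1<a,b<\infty$, then $P_t\omega\to\omega$ weakly in $L^a$, and
\begin{equation}\label{eq2.3}
 dP_t\omega=P_td\omega,\qquad \omega=P_t\omega+dQ_t\omega+Q_td\omega .
\end{equation}
On each ball $B(x,t)$ there is also an operator $K$ with
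\begin{equation}\label{eq2.4}
 \omega=dK\omega+Kd\omega,\qquad |K\omega|(y)\le C\int_{B(x,Ct)}\frac{|\omega|(z)}{|yz|^3}\,d\nu(z).
\end{equation}
For functions, the term $dK\omega$ is replaced by a constant.
\end{proposition}
\begin{proof}
Choose $t$-nets $N_t$. Call a tuple \emph{admissible} if, for some $t$, it lies in the disjoint union $N_t\sqcup N_{t/2}$ and has diameter at most $10t$. By Lemma~\ref{lem2.1}(ii),(iii) and induction on $k\le4$, each admissible $\sigma=(v_0,\dots,v_k)$ has a $(4-k)$-cochain $c_\sigma$ that is $C$-tame at $(v_0,t)$, such that
\[
 \delta c_{(v_0)}=0,\qquad c_{(v_0)}[X]=1,\qquad
 \delta c_\sigma=(-1)^k\sum_i(-1)^ic_{\partial_i\sigma}\quad(k\ge1)
\]
at scale $t/C$. For $k=5$ the last sum vanishes. Put $u_\sigma=\omega_{c_\sigma}$. Then $|u_\sigma|\le Ct^{k-4}$, and $\int u_{(v_0)}=1$ by Proposition~\ref{prop2.2}. This proves the lower bound for $\nu$.

For a $k$-form $\omega$ define the cochain $\mathcal I\omega(\sigma)=\int\omega\wedge u_\sigma$, extended by zero to other tuples. On admissible tuples, $\mathcal Id=\delta\mathcal I$ and $\mathcal I1=1$. Let $S_t$ be the operator $S$ of~\eqref{eq2.1} for $N_t$. Let $h_t$ be the prism operator of~\eqref{eq2.1} with the entries $x_i$ replaced by random points of $N_t$ and the $\xi_i$ taken in $N_{t/2}$. Define $P_t\omega$ and $H_t\omega$ as the forms associated with $S_t\mathcal I\omega$ and $h_t\mathcal I\omega$. Then~\eqref{eq2.2} holds, and
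\[
 P_t1=1,\qquad dP_t=P_td,\qquad P_{t/2}-P_t=dH_t+H_td .
\]

For Lipschitz $g$ and bounded $\omega$, \eqref{eq2.2} shows that $P_t(g\omega)-gP_t\omega\to0$ uniformly. In particular $P_tg\to g$. If $\alpha$ is a Lipschitz form and $P_t\alpha\to\alpha$ weakly, then the bounded forms $P_td\alpha=dP_t\alpha$ converge weakly to $d\alpha$, and hence $P_t(g\,d\alpha)\to g\,d\alpha$. By induction on the degree, weak convergence holds for all Lipschitz forms. These are dense in $L^a$, and the $P_t$ are uniformly bounded. Summing the telescoping identity now gives~\eqref{eq2.3}.

Finally choose $v\in N_t\cap B(x,t)$, and let $K\omega$ be $Q_t\omega$ plus the form associated with $S_t(\mathcal I\omega(v,\cdot))$. The cone identity for cochains gives~\eqref{eq2.4}.
\end{proof}

\subsection{Consequences and reduction to a geodesic metric}
By Mazur's lemma, a pair $(\omega,d\omega)\in L^a\times L^b$ is a norm limit of pairs coming from Lipschitz forms. The Leibniz rule, the chain rule and Stokes' theorem follow under the usual integrability conditions. Cutoff functions localize all these statements.

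By the Riesz potential estimate in Ahlfors regular spaces~\cite[Chapter~3]{H2001}, $Q_t$ and $K$ are bounded from $L^a$ to $L^{a^*}$, where $1<a<4$ and $1/a^*=1/a-1/4$. Also $\|H_s\|_{L^a\to L^b}\le Cs^{1-4/a+4/b}$ for $b\ge a$. So $Q_t\colon L^a\to L^b$ is compact whenever this exponent is positive, the case $b=\infty$ included. We write $P,Q$ when $t$ is fixed.

For functions, \eqref{eq2.4} gives the Sobolev--Poincar\'e and Morrey inequalities, with an enlarged ball on the right. Apply Morrey's inequality to the infimal length of $\eps$-chains from $x$, which is a locally $1$-Lipschitz function, and let $\eps\to0$. This shows that $X$ is quasiconvex. Passing to the bi-Lipschitz equivalent length metric, \emph{we assume that $X$ is geodesic}. Chaining balls along geodesics from the center then removes the enlargement:
\begin{equation}\label{eq2.5}
 \osc_{B(x,r)}g\le Cr^{1-4/a}\|dg\|_{L^a(B(x,r))}\qquad(a>4).
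\end{equation}
The same chains show that bounded subsets of $W^{1,a}(B(x,r))$ are precompact in the supremum norm.

By~\eqref{eq2.4}, the sheaves of forms with $\omega,d\omega\in L^a_{\rm loc}$ form a fine resolution of $\R$, so they compute $H^*(X;\R)$. Pullback by a Lipschitz map into a smooth manifold is a map of resolutions and induces the usual map in cohomology. Integration is a nonzero functional on $H^4(X;\R)$. After replacing $T$ by $-T$ if necessary, it is a positive multiple of evaluation on $[X]$. Integral classes of degree two are Lipschitz pullbacks from complex projective spaces. Hence $\int\omega\wedge\omega'$ is the same positive multiple of the intersection form.

\section{Elliptic estimates and gauge fixing}\label{sec3}

For the rest of the proof, suppose that $X$ also satisfies the hypotheses of Theorem~\ref{thm1.2}. We orient it so that the intersection form is negative definite.

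\subsection{The operator \texorpdfstring{$d^+$}{d+}}
Two-forms split as $\omega=\omega^++\omega^-$, with $*(\omega\wedge\omega)=|\omega^+|^2-|\omega^-|^2$.

\begin{lemma}\label{lem3.1}
There is $p\in(2,3)$ such that every closed $2$-form $\omega\in L^2(B(x,Cr))$ satisfies
\[
 \|\omega\|_{L^p(B(x,r))}\le C\|\omega^+\|_{L^p(B(x,Cr))}+Cr^{4/p-2}\|\omega\|_{L^2(B(x,Cr))}.
\]
\end{lemma}
\begin{proof}
Let $\chi$ be a cutoff function for a ball $B$ of radius $t$. Then $\int\chi\,\omega\wedge\omega=-\int d\chi\wedge K\omega\wedge\omega$, and $K$ maps $L^{8/5}$ to its dual $L^{8/3}$. Writing $\langle\cdot\rangle_B$ for averages, we obtain
\[
 \langle|\omega|^2\rangle_B\le C\langle|\omega^+|^2\rangle_{CB}+C\langle|\omega|^{8/5}\rangle_{CB}^{5/4}.
\]
Gehring's lemma with an inhomogeneous term holds in doubling spaces~\cite[Theorem~3.3]{ZG2005}. It raises the exponent $2$ on the left and in the first term on the right to any sufficiently close $p>2$, which is the assertion.
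\end{proof}

Fix this $p$ and put $q=2p$, so that $4<q<p^*$. Define
\[
 \cW^0=W^{1,q},\qquad
 \cW^1=\{\text{$1$-forms }b\in L^q: db\in L^p\},\qquad
 \cW^+=\{\omega\in L^p:\omega=\omega^+\}.
\]
Stokes' theorem and Lemma~\ref{lem3.1} give
\begin{equation}\label{eq3.1}
 \|db\|_2=\sqrt2\,\|d^+b\|_2,\qquad\|db\|_p\le C\|d^+b\|_p .
\end{equation}

\begin{lemma}\label{lem3.2}
The kernel of $d^+$ on $\cW^1$ is $d\cW^0$. On self-dual $L^2$ forms, $d^+$ has a linear right inverse $\mathsf R$ with $\|\mathsf Ru\|_4+\|d\mathsf Ru\|_2\le C\|u\|_2$. It maps $\cW^+$ boundedly into $\cW^1$.
\end{lemma}
\begin{proof}
The first claim follows from~\eqref{eq3.1} and $H^1(X;\R)=0$. By~\eqref{eq2.3}, a closed $L^2$ form $\omega$ is exact if and only if $P\omega\in d(\im P)$. So the exact forms are a closed subspace, and so are their self-dual parts. A self-dual form orthogonal to these is closed. Its square is nonpositive by definiteness, so it vanishes. Thus every $u$ equals $\omega^+$ for a unique exact $\omega$. Let $\mathsf Ru$ be $Q\omega$ plus a linearly chosen primitive of $P\omega$ in $\im P$.
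\end{proof}

\subsection{Connections}
For an injective linear map $s$, put $\pol(s)=s(s^*s)^{-1/2}$. We realize each Euclidean bundle $E$ as the image of a Lipschitz field $\Pi$ of orthogonal projections in $\R^N$. Approximation followed by $\pol$ shows that isomorphic bundles are Lipschitz isometric. Likewise, a bundle with $W^{1,q}$ transition functions is $W^{1,q}$-isometric to a Lipschitz one.

A \emph{connection} is an operator $d_A=\Pi d+a$ with $a\in\cW^1(\mathfrak{so}(E))$. Its curvature $F_A$ lies in $L^p$. We speak of an \emph{$L^q$ connection} if only $a\in L^q$ is required. Pullback from a Grassmannian and transgression give the Chern--Weil formula
\begin{equation}\label{eq3.2}
 \int\tr F_A^2=\|F_A\|_2^2-2\|F_A^+\|_2^2=-\kappa\,p_1(E)[X],
\end{equation}
where $F^2=F\wedge F$ and $\kappa>0$ depends only on $X$.

\subsection{Small curvature gives a small connection form}
Let $V$ be oriented of rank three. A \emph{frame} is a field $g$ of oriented isometries $\R^3\to V$ of class $W^{1,q}_{\rm loc}$. Its connection form is $g^*d_Ag$. Put
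\[
 \alpha_A(x,r)=r^{1-4/q}\inf_g\|d_Ag\|_{L^q(B(x,r))}.
\]
This quantity is invariant under scaling and gauge transformations, and it is continuous in $A\in L^q$. It tends to zero with $r$, uniformly in $x$ and on $L^q$-bounded sets.

\begin{lemma}\label{lem3.3}
Let $U\subset U'\subset B(x,Mr)$ with $U$ open, and suppose that every loop in the $r$-neighborhood of $U$ is null-homotopic in $U'$. If $\alpha_A(y,r)<\eta\le\eta(M)$ for all $y\in U'$, then $U$ carries a frame $g$ with $r^{1-4/q}\|d_Ag\|_{L^q(U)}\le C(M)\eta$.
\end{lemma}
\begin{proof}
Rescale so that $r=1$, and put $s=1/20$. Take an $s$-net $\{y_i\}$ of $U'$ and frames $g_i$ on $B(y_i,1)$ with $\|d_Ag_i\|_q<\eta$. Let $\Sigma'$ be the $2$-complex formed by the subsets of the net of diameter at most $6s$. By~\eqref{eq2.5}, for each edge $ij$ the transition function $g_i^*g_j$ is within $C\eta$ of a constant $\gamma_{ij}=\gamma_{ji}^{-1}$ on $B(y_i,14s)$. The product of these constants around a triangle is within $C\eta$ of $1$.

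Let $\Sigma$ be the subgraph spanned by the vertices within $2s$ of $U$. Realize a loop of $\Sigma$ by a broken geodesic, subdivide a null-homotopy finely, and move its vertices to the net. This contracts the loop in $\Sigma'$. Rotate the frames so that $\gamma_{ij}=1$ on a spanning forest of $\Sigma$. Only finitely many pairs $(\Sigma',\Sigma)$ occur, so each remaining edge closes a loop that is filled by at most $C(M)$ triangles. Hence $|\gamma_{ij}-1|\le C(M)\eta$ on all of $\Sigma$. Take $g=\pol(\sum\phi_ig_i)$, where $\{\phi_i\}$ is the partition of unity of the net.
\end{proof}

\begin{proposition}\label{prop3.4}
There are $L\ge1$ and $\eps_0>0$ with the following property. If a connection on $B(x,Lr)$ satisfies
\[
 \mathcal E:=\|F_A\|_{L^2(B(x,Lr))}+r^{2-4/p}\|F_A^+\|_{L^p(B(x,Lr))}\le\eps_0,
\]
then $\alpha_A(x,r)\le C\mathcal E\le1$.
\end{proposition}
\begin{proof}
For a large constant $M$, let $\alpha_k$ be the supremum of $\alpha_A(y,2^{-k}r)$ over $|xy|\le2M(1-2^{-k})r$. Suppose that $\alpha_{k+1}<\eta$, with $\eta$ small. Fix $y$ as in the definition of $\alpha_k$, and rescale so that $2^{-k}r=1$. Lemma~\ref{lem3.3} gives a frame on a large ball about $y$ whose connection form satisfies $\|a\|_q\le C\eta$. Since $da=F_A-a\wedge a$, Lemma~\ref{lem3.1} gives $\|da\|_p\le C(\mathcal E+\eta^2)$ on a smaller ball. On $B(y,1)$ the function $u=Ka$ therefore satisfies
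\[
 \|u\|_\infty\le C\eta,\qquad\|a-du\|_q=\|Kda\|_q\le C(\mathcal E+\eta^2).
\]
Rotating the frame by $e^{-u}$ replaces $a$ by $a-du+O(|u|(|a|+|du|))$. Thus $\alpha_k\le C\mathcal E+C\alpha_{k+1}^2$ whenever $\alpha_{k+1}$ is small. Since $\alpha_k\to0$, downward induction gives $\alpha_0\le2C\mathcal E$.
\end{proof}

\section{A lower bound for the index}\label{sec4}

\subsection{Fredholm theory}
A \emph{gauge operator} for $E$ is a bounded map $G\colon\cW^1(E)\to\cW^0(E)$ such that $1-d_AG\colon\cW^1\to L^q$ is compact. The condition does not depend on $A$, because $\cW^0\to C^0$ is compact. Gauge operators form a convex set, which contains $\Pi Q$ by~\eqref{eq2.3} and $q<p^*$. Applying the definition to $d_As$ shows that $Gd_A-1$ is compact on $\cW^0$.

\begin{lemma}\label{lem4.1}
The operator $(G,d_A^+)\colon\cW^1\to\cW^0\oplus\cW^+$ is Fredholm. Its real index $\ind E$ depends only on the isomorphism class of $E$, is additive, and equals $-1$ for the trivial real line bundle. The space $d_A\cW^0$ is closed and has a closed complement $\cS$ whose bounded subsets are precompact in $L^q$. Moreover,
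\begin{equation}\label{eq4.1}
 \ind(d_A^+|_{\cS})=\ind E+\dim\ker d_A .
\end{equation}
\end{lemma}
\begin{proof}
We have $\|b\|_q\le C\|Gb\|+\|(1-d_AG)b\|_q$, and~\eqref{eq3.1} gives $\|db\|_p\le C\|d_A^+b\|_p+C\|b\|_q$. So the operator has closed range and finite-dimensional kernel. Its index, possibly $-\infty$, is therefore independent of $(A,G)$ and additive.

Since $Gd_A$ is Fredholm of index zero, $d_A\cW^0$ is closed and has a complement $\cS$ that differs from $\ker G$ by finite-dimensional spaces. The inclusion $\ker G\to L^q$ is compact by definition. Composing $(G,d_A^+)$ with $(s,b)\mapsto d_As+b$ on $\cW^0\oplus\cS$ gives an operator that is triangular up to the compact map $s\mapsto F_A^+s$. This proves~\eqref{eq4.1}. Lemma~\ref{lem3.2} now gives $\ind\R=-1$. Every bundle is a summand of a trivial one, so all indices are finite.
\end{proof}

We call $\cS$ a \emph{slice}. The following inequality replaces the index theorem.

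\begin{proposition}\label{prop4.2}
A complex line bundle $\cL$ satisfies $\ind\cL\ge-2c_1(\cL)^2[X]-2$.
\end{proposition}
\begin{proof}
Let $E_k$ be the quaternionic line bundle with $c_2[X]=k$. On $X$, bundles with group $SU(n)$, $n\ge2$, are classified by $c_2$. Thus $E_k\oplus E_1\cong E_{k+1}\oplus E_0$. For $E_1$ the operator in Lemma~\ref{lem4.1} can be chosen quaternion-linear, so its index is divisible by four. It follows that $\ind E_k=4ak-4$ for some $a\in\Z$. Lemma~\ref{lem4.3} below gives $a\ge1$. Finally, $\cL\oplus\overline\cL\cong E_k$ with $k=-c_1(\cL)^2[X]\ge0$, and $\cL\cong\overline\cL$ as real bundles.
\end{proof}

\subsection{An instanton at a density point}
\begin{lemma}\label{lem4.3}
There is $k\ge1$ with $\ind E_k\ge0$.
\end{lemma}
\begin{proof}
\emph{Step 1: the connection.} By Lusin's theorem and the density theorem, we can choose a positively oriented bi-Lipschitz piece $\varphi\colon\Omega\to X$ of $T$ as follows. The multiplicity is constant, and the inner product is continuous on $\Omega\subset\R^4$ and Euclidean at $0$. The origin is a density point of $\Omega$, and $x_0=\varphi(0)$ is a $\nu$-density point of $\varphi(\Omega)$. Then $\dist(x,\varphi(\Omega))=o(|x_0x|)$. A Lipschitz extension $\psi$ of $\varphi^{-1}$ therefore satisfies $|\psi(x)|\asymp|x_0x|$ in a neighborhood of $x_0$.

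Let $\beta$ be a cutoff supported in this neighborhood and equal to $1$ near $x_0$. Put $\psi_r=\psi/(r\beta)\colon X\to\mathbb S^4$, with value $\infty$ where $\beta=0$. Let $(E,A)$ be the pullback under $\psi_r$ of the standard anti-self-dual instanton, that is, of the tautological bundle over $\mathbb{HP}^1$ with its projection connection. With $w(x)=r/(r^2+|x_0x|^2)$ we have
\[
 |d\Pi|\le Cw,\qquad|F_A|\le Cw^2,\qquad\|w\|_4\le C,\qquad\|w\|_{L^4(X\setminus B(x_0,Mr))}\le C/M .
\]
The part of $B(x_0,Mr)$ outside $\varphi(\Omega)$ has measure $o(r^4)$. Hence, as $r\to0$,
\begin{equation}\label{eq4.2}
 \|F_A^+\|_2\to0,\qquad\int\tr F_A^2\ge C^{-1}.
\end{equation}
By~\eqref{eq3.2}, $E\cong E_k$ with $k\ge1$. Constants below are independent of $r$ unless we say otherwise.

\emph{Step 2: sections.} Write $[g]=(\int w^4|g|^3\,d\nu)^{1/3}$. We claim that
\begin{equation}\label{eq4.3}
 [s]\le C\|w\,d_As\|_2\qquad(s\in\cW^0(E)).
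\end{equation}
Put $D=\|w\,d_As\|_2$ and $B_j=B(x_0,2^jr)$. On $CB_j$ we have $w\ge C^{-1}4^{-j}/r$. By the Sobolev--Poincar\'e inequality, the $L^3$ mean oscillation of $|s|$ on $B_j$ is at most $C2^jD$. On $B_j\setminus B_{j-1}$ we have $w^4\nu(B_j)\le C2^{-4j}$. Summation gives $[\,|s|-m\,]\le CD$, where $m$ is the mean of $|s|$ on $B_0$.

The curvature takes values in $\mathfrak{sp}(1)$, so $\langle F_As\wedge F_As\rangle=-\frac14|s|^2\tr F_A^2$. By Stokes' theorem and the Bianchi identity,
\[
 \Bigl|\int|s|^2\tr F_A^2\Bigr|=4\Bigl|\int\langle d_As\wedge F_A\wedge d_As\rangle\Bigr|\le CD^2 .
\]
With~\eqref{eq4.2} this gives $m^2\le CD^2+CmD$, and~\eqref{eq4.3} follows.

\emph{Step 3: self-dual forms.} We claim that, for small $r$, every self-dual $E$-valued $\omega\in L^2$ with $d_A\omega\in L^{4/3}$ satisfies
\begin{equation}\label{eq4.4}
 \|\omega\|_2\le C\|d_A\omega\|_{4/3}.
\end{equation}
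Otherwise there is a sequence $r\to0$ with $\|\omega_r\|_2=1$ and $\|d_A\omega_r\|_{4/3}\to0$. The forms $d\omega_r=d_A\omega_r+d\Pi\wedge\omega_r$ are bounded in $L^{4/3}$. Transplant $\omega_r$ from $\varphi(\Omega)$ to $\Omega/r$ and take a weak $L^2$ limit on $\R^4$. Testing with pullbacks of smooth forms shows that the limit is a self-dual form that is closed for the instanton connection. It remains weakly closed across $\infty$, and so is smooth on $\mathbb S^4$. It vanishes by the Weitzenb\"ock formula, as in~\cite[Section~6]{AHS1978}. Thus $\int\omega_r\wedge\psi_r^*\phi\to0$ for every smooth compactly supported $2$-form $\phi$.

The same holds with $\psi_r^*\phi$ replaced by $g_0\,dg_1\wedge dg_2$, where the $g_i$ may depend on $r$, $|g_i|\le M$, $\Lip g_i\le M/r$, and $g_0$ is supported in $B(x_0,Mr)$. Indeed, by the Arzel\`a--Ascoli theorem and the choice of $x_0$, along a subsequence each $g_i$ is uniformly $\eps$-close on $B(x_0,2Mr)$ to a fixed smooth function of $\psi_r$ with a comparable Lipschitz bound. Replacing the $g_i$ one at a time and integrating by parts changes the integral by at most $C(M)\eps$. By the construction of $P_t$, it follows that
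\begin{equation}\label{eq4.5}
 \|P_t\omega_r\|_{L^2(B(x_0,Mr))}\to0\qquad\text{if $t\asymp\eps r$, with $\eps$ and $M$ fixed.}
\end{equation}

Put $b=\mathsf R\omega_r$, componentwise. Let $\chi$ be a cutoff for $B(x_0,Mr)$, and put $\gamma=\chi\,d\Pi\wedge b$. Integration by parts gives
\[
 1=\int\langle\omega_r\wedge db\rangle\le\Bigl|\int\langle\omega_r\wedge\gamma\rangle\Bigr|+C/M+o(1).
\]
Here $\|\gamma\|_2\le C$ and $\|\gamma\|_4+\|d\gamma\|_2\le C/r$. Insert~\eqref{eq2.3} with $t\asymp\eps r$. The term containing $P_t$ tends to zero by~\eqref{eq4.5}. The other two are bounded by
\[
 \|Q_t\omega_r\|_2\|d\gamma\|_2+\|Q_td\omega_r\|_{4/3}\|\gamma\|_4\le C\eps .
\]
For large $M$ and small $\eps$ this is a contradiction.

\emph{Step 4: conclusion.} Let $G'$ be the orthogonal projection onto the closure of $d_A\cW^0$ in the norm $\|wb\|_2$, followed by $d_A^{-1}$. By~\eqref{eq4.3} it is well defined, and H\"older's inequality gives
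\begin{equation}\label{eq4.6}
 \|F_A^+G'b\|_2\le\Bigl(\int|F_A^+|^6w^{-8}\,d\nu\Bigr)^{1/6}[G'b]\le C\|F_A^+\|_2^{1/3}\|b\|_4 .
\end{equation}
For fixed $r$, the map $G'\colon L^2\to W^{1,2}$ and the form $F_A^+$ are bounded. So $d'=d_A^+-F_A^+G'$ is a compact perturbation of $d_A^+$, and $d'd_A=0$.

Let $\omega\in L^{p'}$, $p'=p/(p-1)$, be a self-dual form annihilating the range of $d'$. Then $d_A\omega\in L^2$, and hence $d\omega\in L^{4/3}$. For $u\in\cW^+$ we get $|\int\langle\omega\wedge u\rangle|=|\int\langle d\omega\wedge\mathsf Ru\rangle|\le C\|d\omega\|_{4/3}\|u\|_2$, so $\omega\in L^2$. Now~\eqref{eq4.6} gives $\|d_A\omega\|_{4/3}=o(1)\|\omega\|_2$, and $\omega=0$ by~\eqref{eq4.4} if $r$ is small. Thus $d'$ maps a slice onto $\cW^+$. Since $\ker d_A=0$, formula~\eqref{eq4.1} gives $\ind E\ge0$.
\end{proof}

\section{The parity obstruction}\label{sec5}

\subsection{The reducible connection}
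Let $\cL$ be the line bundle with $c_1(\cL)=e$, and put $V=\R\oplus\cL$. Then $\mathfrak{so}(V)\cong V$, and $\ind\cL=2l$ with $l\ge1$ by Proposition~\ref{prop4.2}. By~\eqref{eq3.2}, every connection on $V$ satisfies
\begin{equation}\label{eq5.1}
 \|F_A\|_2^2\le3\kappa+2\|F_A^+\|_2^2 .
\end{equation}
Let $\cA$ be the space of connections on $V$, let $\cA^q$ be the space of $L^q$ connections, and let $\cG$ be the Banach Lie group of $W^{1,q}$ sections of $SO(V)$. The action on $\cA$ is smooth. A gauge transformation $g$ relating two connections satisfies $dg=ga-a'g$ locally. Together with the compactness of $\cW^0\to C^0$, this shows that the action is proper. The inverse function theorem therefore identifies $\cA/\cG$ near $[A]$ with a ball in a slice modulo the stabilizer of $A$, as in~\cite[Section~4.2]{DK1990}. We call $A$ \emph{reducible} if its stabilizer is nontrivial.

\begin{lemma}\label{lem5.1}
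Up to gauge there is exactly one reducible connection $A_*$ with $F^+=0$. It preserves the splitting of $V$, and its stabilizer is the circle of rotations of $\cL$. Every reducible connection is gauge equivalent to one with $\|F_A-F_{A_*}\|_2=\sqrt2\,\|F_A^+\|_2$.
\end{lemma}
\begin{proof}
The axis of a nontrivial parallel rotation is a parallel line bundle, which is trivial because $H_1(X;\Z)=0$. So $V=\R\oplus\cL'$. Comparing $w_2$ and $p_1$ gives $c_1(\cL')=e+2v$ with $(e+2v)^2=e^2$. Thus $v$ and $e+v$ are orthogonal, and their squares add up to $-2$ or $-3$. If both were nonzero, one would have square $-1$ and nonzero product with $e$. Hence $c_1(\cL')=\pm e$, and after a gauge transformation the connection preserves the given splitting.

Split connections differ by scalar $1$-forms. Existence, uniqueness and the last identity therefore follow from Lemma~\ref{lem3.2} and~\eqref{eq3.1}. A parallel rotation commutes with the nonzero curvature of $A_*$, so it is a constant rotation of $\cL$.
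\end{proof}

\subsection{Compact perturbations}
We need the argument of~\cite{FS1984} for continuous perturbations with auxiliary unknowns. Let $\cY$ be a Banach space on which the continuous sections of $SO(V)$ act smoothly by linear isometries. Let
\[
 \mathcal K\colon\cA^q\times\cY\longrightarrow\cW^+(\mathfrak{so}(V))\oplus\cY
\]
be continuous and $\cG$-equivariant. Assume that $\mathcal K(\mathcal C\times\cY)$ is precompact for every compact $\mathcal C\subset\cA^q$, and that $\mathcal K(A,w)=0$ for $A$ near $A_*$. Put
\[
 \mathcal M=\{(A,w)\in\cA\times\cY:(F_A^+,w)=\mathcal K(A,w)\}/\cG .
\]

\begin{proposition}\label{prop5.2}
If $[A_*,0]$ is the only point of $\mathcal M$ whose connection is reducible, then $\mathcal M$ is not compact.
\end{proposition}
\begin{proof}
Choose the slice at $A_*$ as $\cS_\R\oplus\cS_\cL$, with $\cS_\cL$ complex. The stabilizer acts on $\cS_\cL$ by scalar multiplication. The operator $d^+_{A_*}$ is an isomorphism on the real summand and has complex index $l$ on the other. So there is a complex linear map $\Theta$ of finite rank on $\cS_\cL$ such that $d^+_{A_*}-t\Theta$ is onto for every $t\ne0$.

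Suppose that $\mathcal M$ is compact, with image $\mathcal M_0\subset\cA/\cG$. Around each point of $\mathcal M_0$ take a small closed slice ball. We require that $\mathcal K$ vanish over the ball at $A_*$ and that the other balls contain no reducible connection. On the compact intersection of $\mathcal M_0$ with the boundary of a ball, the $L^2$ norm has a positive minimum. A function of the $L^2$ norm therefore gives a cutoff for the ball that is smooth near $\mathcal M_0$. We obtain a finite smooth partition of unity subordinate to these balls on a closed neighborhood $\mathcal N$ of $\mathcal M_0$.

Bounded subsets of a slice are precompact in $L^q$. By~\eqref{eq3.1}, the map $(F_A^+,w)$ is therefore proper over each closed slice ball, and so is any compact perturbation of it. In particular, $\|(F_A^+,w)-\mathcal K\|$ is bounded below over $\partial\mathcal N$. Apply Schauder projections to $\mathcal K$ in the irreducible balls, patch the results by the partition of unity, and add a small multiple of a cutoff of $\Theta$. This gives an arbitrarily close uniform approximation
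\[
 \mathcal K'(A,w)=\sum_{i=1}^Jt_i(A,w)\,s_i(A)
\]
with bounded continuous invariant functions $t_i$ and smooth equivariant maps $s_i$. Near $A_*$ it equals $t\Theta$ for a constant $t\ne0$, and the $t_i$ are constant there. Each $s_i$ has precompact range on every slice ball, because the gauge transformations between two balls are precompact in $C^0$. Hence the moduli space $\mathcal M'$ of $\mathcal K'$ over $\mathcal N$ is compact and avoids $\partial\mathcal N$.

Its only reducible point is $[A_*,0]$, and near this point it is cut out transversally as $\C^l/\mathbb S^1$. Remove a small open cone around that point. Adding further sections $s_i$ with $t_i=0$, we may assume that the $s_i$ span the cokernels along the compact remainder. Near it,
\[
 \Bigl\{([A,w],a):a\in\R^J,\ (F_A^+,w)=\sum a_is_i(A)\Bigr\}
\]
is then a smooth manifold. Its dimension is $2l-1+J$ by~\eqref{eq4.1}. In it, $\mathcal M'$ is the zero set of the continuous map $(a_i-t_i(A,w))_i$, which is smooth and transverse to zero near the boundary of the cone. Approximate it by a smooth transverse map without changing it there. We obtain a compact manifold $Z$ of irreducible configurations with $\partial Z=\mathbb{CP}^{l-1}$.

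The fiber of $V$ at a base point defines a rank three bundle over $Z$. On $\partial Z$ it is the sum of a trivial line and the Hopf bundle. So $w_2^{l-1}[\partial Z]\ne0$, which is impossible for a class that extends over $Z$.
\end{proof}

\section{Almost flat connections on annuli}\label{sec6}

\subsection{Finite-dimensional models}
Fix a center $x$ and a radius $R$, and rescale the metric so that $R=1$. All constants in this section are independent of $x$ and $R$.

Let $r=1/(100L)$, and let $\{x_i\}_{i\in I}$ be an $r$-net of $\{z:1\le|xz|\le10\}$. The size of $I$ is bounded. So we can choose $\varrho\in[2r,3r]$ such that no distance $|x_ix_j|$ lies in $[2\varrho,2\varrho+2\gamma]$, with a uniform $\gamma>0$. Put $U_i=B(x_i,\varrho)$, write $i\sim j$ if $U_i\cap U_j\ne\emptyset$, and set
\[
 W=\bigcup_iU_i,\qquad \widehat U_i=\bigcup_{j\sim i}U_j .
\]
The balls $B(x_i,\varrho+\gamma)$ have the same intersection graph. Let $\tilde\phi_i$ be a cutoff supported in this larger ball and equal to $1$ on $U_i$. Modify it to vanish at the other net points, and normalize. This gives uniformly Lipschitz functions $\phi_i\ge0$ on $W$ with $\sum\phi_i^2=1$ and $\phi_i(x_i)=1$.

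Inequality~\eqref{eq2.5} holds on every connected union of the $U_i$. For this reason no estimate below requires a connection outside $W$. For an $L^q$ connection on $W$ put
\[
 \alpha_i(A)=\inf_g\|d_Ag\|_{L^q(\widehat U_i)},\qquad\alpha_W(A)=\max_i\alpha_i(A).
\]
If $A$ has a small connection form $a$ in some frame on $\widehat U_i$, then
\begin{equation}\label{eq6.1}
 \alpha_i(A)=\inf_{\zeta}\|a+d\zeta\|_{L^q(\widehat U_i)}+O(\|a\|_q^2).
\end{equation}
Indeed, by~\eqref{eq2.5} both infima may be restricted to competitors $e^\zeta$, respectively $\zeta$, with $\|\zeta\|_\infty+\|d\zeta\|_q\le C\|a\|_q$.

Let $V_i=V_{x_i}$. Let $Y$ be the compact manifold of families $y=(y_{ij})_{i\sim j}$ of oriented isometries $y_{ij}\colon V_j\to V_i$ with $y_{ii}=1$ and $y_{ji}=y_{ij}^{-1}$. The group $H=\prod SO(V_i)$ acts on $Y$. Define the discrete curvature and the flat locus by
\[
 f(y)=(y_{ij}y_{jk}y_{ki}-1)_{i\sim j\sim k\sim i},\qquad Y_0=f^{-1}(0).
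\]
Up to isomorphism, only finitely many pairs $(Y,f)$ occur.

If $|f(y)|$ is small, the symmetric matrix $(\phi_i\phi_jy_{ij})$ on $\bigoplus V_i$ is close to a projection of rank three. Let $\Pi_y$ be the corresponding spectral projection. Let $\nabla^y=\Pi_yd$, with curvature $F_y$. On $\widehat U_i$ the bundle $\im\Pi_y$ has the frame
\[
 g_i^y=\pol\Bigl(\Pi_y\sum_{j\sim i}\tilde\phi_j\,(\phi_ky_{kj}y_{ji})_{k\in I}\Bigr),\qquad g_i^y(x_i)=1_{V_i}.
\]
Call a function of $y$ \emph{divisible} if it has the form $\Xi(y)f(y)$, where the linear map $\Xi(y)$ is uniformly bounded and uniformly Lipschitz in $y$. The following are divisible, uniformly on their domains:
\begin{equation}\label{eq6.2}
 F_y,\qquad\nabla^yg_i^y,\qquad\bigl((g_i^y)^*g_j^y\bigr)(x_i)-y_{ij},\qquad
 \mathrm{pr}_i\Pi_y-\phi_i(g_i^y)^*\ \text{ and its differential}.
\end{equation}
To see this on $U_k$, note that only indices adjacent to $k$ occur there. Identifying each $V_j$ with $V_k$ by $y_{kj}$ makes the formulas smooth functions of the holonomies of triangles at $k$. If these are trivial, every $g_i^y$ equals $(\phi_j)_j$, which is parallel because $\sum\phi_j\,d\phi_j=0$. All quantities in~\eqref{eq6.2} then vanish, and Taylor's formula proves the claim.

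A \emph{model} consists of $y$ and a $W^{1,q}$ isometry $u\colon V|_W\to\im\Pi_y$ with $u(x_i)=1_{V_i}$ for all $i$. Its connection is $\Gamma=u^*\nabla^y$. Its \emph{error} with respect to $A$ is $\|\Gamma-A\|_{L^q(W)}+|f(y)|$.

We parametrize models by the space $\cP$ of pairs $\pi=(\eta,\zeta)$. Here $\eta_{ij}\in\mathfrak{so}(V_j)$ for the edges with $i<j$, and $\zeta\in W^{1,q}(W;\mathfrak{so}(V))$ vanishes at every $x_i$. We use the norms $\|\pi\|_\infty=|\eta|+\|\zeta\|_\infty$ and $\|\pi\|=\|\pi\|_\infty+\|d_A\zeta\|_q$. Let $\cP^0$ be the space of pairs in which $\zeta$ is merely bounded and continuous.

\begin{lemma}\label{lem6.1}
There are $\eps_1,\eps_2>0$ with the following property. Each $L^q$ connection with $\alpha_W(A)<\eps_2$ determines, continuously and equivariantly, a family of models $(y_\pi,u_\pi)$, $\|\pi\|_\infty\le2\eps_1$, with connections $\Gamma_\pi$. Changing $\zeta$ changes the model by a gauge transformation. The map $\Phi(\pi)=(\Gamma_\pi-A,f(y_\pi))$ satisfies:
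\begin{enumerate}
\item $\|\Phi(0)\|\le C\alpha_W(A)$, and $\Phi$ has uniformly bounded first and second derivatives near $0$;
\item every model with sufficiently small error $s$ belongs to the family, with $\|\pi\|\le Cs$;
\item $\Phi(\pi)=\Phi(0)+D_\pi\pi$, where the linear operators $D_\pi$ on $\cP$ are uniformly bounded below, are defined and continuous for $\pi\in\cP^0$ with $\|\pi\|_\infty\le\eps_1$, and satisfy $\|D_\pi-D\Phi(0)\|\le C\|\pi\|_\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Minimize $\|d_As_i\|_{L^q(\widehat U_i)}$ among sections of $\mathrm{Hom}(V_i,V)$ with $s_i(x_i)=1$. By~\eqref{eq2.5} and uniform convexity, the minimizer is unique and depends continuously on $A$. The minimum is at most $\alpha_i(A)$, so $s_i^*s_i$ is close to $1$. Hence $g_i=\pol(s_i)$ is a frame with $\|d_Ag_i\|_q\le C\alpha_i(A)$. Put
\[
 \iota=(\phi_ig_i^*)_i,\qquad
 (y_\pi)_{ij}=(g_i^*g_j)(x_i)\,e^{\eta_{ij}}\quad(i<j),\qquad
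 u_\pi=\pol(\Pi_{y_\pi}\iota)\,e^\zeta .
\]
The function $g_i^*g_j$ has oscillation $O(\alpha_W(A))$ on the union of the $U_k$ with $k\sim i$ and $k\sim j$. So for $\pi=0$ the quantities $f(y_\pi)$ and $u_\pi-\iota$ are $O(\alpha_W(A))$, the latter in the covariant $W^{1,q}$ norm. Also $\iota^*d_A\iota=\sum\phi_i^2g_i\,d_Ag_i^*$ is $O(\alpha_W(A))$ in $L^q$. This proves (i); the derivative bounds follow from the formulas.

If $(y,u)$ has error $s$, then~\eqref{eq6.2} gives $\|d_A(u^*g_i^y)\|_q\le Cs$. Thus $\alpha_W(A)\le Cs$, and by~\eqref{eq2.5} the frames $u^*g_i^y$ and $g_i$ differ by $O(s)$ in $W^{1,q}$. Using~\eqref{eq6.2} again, $y_{ij}=(g_i^*g_j)(x_i)+O(s)$ and $u=\iota+O(s)$. This proves (ii).

In particular $\|\pi\|\le C\|\Phi(\pi)\|$ for small $\pi$. Apply this on a sphere of small fixed radius and use Taylor's formula. If $\eps_2$ is small, it follows that $D\Phi(0)$ is uniformly bounded below. Finally,
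\[
 \Gamma_\pi-\Gamma_0=\frac{1-e^{-\operatorname{ad}\zeta}}{\operatorname{ad}\zeta}\,d_{\Gamma_0}\zeta+e^{-\zeta}(\Gamma_{(\eta,0)}-\Gamma_0)e^\zeta .
\]
Write the increments in $\eta$ as integrals of derivatives applied to $\eta$. Freezing the coefficients of $d_{\Gamma_0}\zeta$ and $\eta$ defines $D_\pi$ and proves (iii).
\end{proof}

\subsection{The Chern--Simons function}
Let $\chi=\chi_R$ be the function of $|xz|/R$ that equals $1$ on $[0,4]$, vanishes on $[5,\infty)$, and is linear in between. For connections with difference $a=A-A'$, put
\begin{equation}\label{eq6.3}
 \cs(A,A')=-\int d\chi\wedge\tr\bigl(a\wedge(F_A+F_{A'}-\tfrac13a\wedge a)\bigr).
\end{equation}
This is the integral from $A'$ to $A$ of the closed $1$-form $\dot A\mapsto-2\int d\chi\wedge\tr(\dot A\wedge F_A)$, which annihilates infinitesimal gauge transformations. In particular $\cs(A,A'')=\cs(A,A')+\cs(A',A'')$. The $3$-form multiplying $d\chi$ in~\eqref{eq6.3} is a primitive of $\tr F_A^2-\tr F_{A'}^2$.

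\begin{lemma}\label{lem6.2}
Each connection with small $\alpha_W(A)$ determines a number $c_R(A)$ such that, for every model with small error,
\begin{equation}\label{eq6.4}
 c_R(A)=\cs(A,\Gamma)+c_0(y)+\Xi_y(f(y),f(y)).
\end{equation}
The bilinear form $\Xi_y$ is uniformly bounded and uniformly Lipschitz in $y$. The function $c_0$ is real analytic and $H$-invariant near $Y_0$, and it vanishes on $Y_0$. Only finitely many triples $(Y,f,c_0)$ occur.

If the quantity $\|F_A\|_2+R^{2-4/p}\|F_A^+\|_p$, computed on $\{R/100\le|xz|\le100R\}$, is small, then
\begin{equation}\label{eq6.5}
 c_{2R}(A)-c_R(A)=\int(\chi_{2R}-\chi_R)\tr F_A^2 .
\end{equation}
Moreover, $c_R(A)\to0$ uniformly as this quantity tends to zero.
\end{lemma}
\begin{proof}
The map $\phi=(\phi_i)$ sends $W$ into the spherical complex $\Sigma\subset\R^I$ of nonnegative unit vectors supported on cliques. Put $Z=\phi_\#\partial(T\llcorner\chi)$. By slicing, for some $s\in(0,1)$ the current $Z_s=\phi_\#\partial(T\llcorner\{\chi>s\})$ is an integral cycle of bounded mass. The difference $Z-Z_s$ bounds $\phi_\#(T\llcorner(\chi-1_{\{\chi>s\}}))$.

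In a compact Lipschitz neighborhood retract, integral cycles of bounded mass lie in finitely many homology classes, and homologous ones differ by the boundary of an integral current of bounded mass~\cite[4.2.17, 4.4.2 and 4.4.4]{Fe1969}. Hence $Z=Z_0+\partial S$, where $Z_0$ belongs to a fixed finite list and $S$ is a rectifiable current in $\Sigma$ with real multiplicities and bounded mass.

The formula for $\Pi_y$ makes sense on a product of neighborhoods of $Y_0$ and $\Sigma$, and it is analytic there. Let $\mathbb F$ be its curvature on this product. Integrating $\tr\mathbb F^2$ over $Z_0$ gives a closed invariant analytic $1$-form near $Y_0$. It vanishes at points of $Y_0$, where $F_y=0$. The algebraic set $Y_0$ is locally connected by piecewise smooth paths. So this form has a unique germ of a primitive $c_0$ that vanishes on $Y_0$.

With $Z$ in place of $Z_0$, the primitive is $c_0(y)+S(\tr F_y^2)$. Since $F_y$ is divisible on each face of $\Sigma$, the last term has the form $\Xi_y(f,f)$. Along a path of models, the derivative of this primitive is $-2\int d\chi\wedge\tr(\dot\Gamma\wedge F_\Gamma)$. So the right side of~\eqref{eq6.4} is constant along the path. By Lemma~\ref{lem6.1}(ii) it is independent of the model, and we take it as the definition of $c_R(A)$.

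For the last assertions, repeat the construction of models on the wider annulus $\{1/2\le|xz|\le50\}$. By Proposition~\ref{prop3.4}, $A$ has a model there with small error. By compactness of $Y$, its parameter $y$ is close to $Y_0$. So there is a flat connection $\Gamma$ on the wider annulus with $\|A-\Gamma\|_q$ as small as we wish. On the annuli for $R$ and $2R$, Proposition~\ref{prop3.4} gives $\alpha_W(\Gamma)=0$. Thus $\Gamma$ is the connection of a model with $f=0$ on each of them. Both numbers in~\eqref{eq6.5} are therefore $\cs(A,\Gamma)$, computed with the respective cutoffs. Stokes' theorem gives~\eqref{eq6.5}, and~\eqref{eq6.3} shows that $c_R(A)$ is small.
\end{proof}

\subsection{Contraction toward the flat locus}
The set $Y_0$ can be very singular. Nevertheless, one can contract toward it so that $f$ and $c_0$ behave like homogeneous functions of degrees one and two. Put $\rho=(|f|^4+c_0^2)^{1/4}$.

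\begin{lemma}\label{lem6.3}
There are $\rho_0>0$, an increasing function $\mu$ with $t\le\mu(t)\to0$ as $t\to0$, and $H$-equivariant maps $\theta_\lambda\colon\{\rho\le\rho_0\}\to Y$, jointly continuous for $0<\lambda\le1$, with the following properties. The map $\theta_1$ is the identity, and for $y'=\theta_\lambda y$ and $t=\rho(y)$,
\[
 |y'-y|\le\mu(t),\qquad|f(y')-\lambda f(y)|\le\lambda t\,\mu(t),\qquad|c_0(y')-\lambda^2c_0(y)|\le\lambda^2t^2\mu(t).
\]
\end{lemma}
\begin{proof}
It suffices to treat one of the finitely many triples, and we may assume $Y_0\ne Y$. Give $\{0<\rho\le\rho_0\}$ the invariant Riemannian metric induced by the bounded embedding
\[
 \Psi(y)=\bigl(y,\ f(y)/\rho(y),\ c_0(y)/\rho(y)^2\bigr).
\]
Let $g(t)$ be the minimum of $|\nabla\rho|$ on the compact level set $\{\rho=t\}$. These objects are globally subanalytic. By definable choice and the monotonicity theorem~\cite{DM1996}, for small $t$ there is a $C^1$ curve $y(t)$ of minimizers along which each coordinate of $\Psi$ is monotone. This curve has finite length. Differentiating $\rho(y(t))=t$ gives $1\le g(t)|\dot y(t)|$. Thus $g>0$, and $1/g$ is integrable at zero.

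Let $\theta_\lambda$ follow the field $-\nabla\rho/|\nabla\rho|^2$ from level $t$ to level $\lambda t$, and let it fix $Y_0$. Then $|\Psi(y')-\Psi(y)|\le\int_0^tds/g(s)$ for every $\lambda$. This gives the three inequalities and the continuity along $Y_0$.
\end{proof}

We decrease $\eps_1$, and then $\eps_2$, so that $\theta_\lambda y_\pi$ is defined for $\|\pi\|_\infty\le\eps_1$ and lies in the range where the formula for $u_\pi$ makes sense.

\section{The perturbed equation}\label{sec7}

\subsection{The perturbation on one annulus}
Suppose that a connection is close to a model on $W$, say $A_1=\Gamma+b$. Let $\Gamma'$ be obtained from $\Gamma$ by replacing $y$ with $\theta_\lambda y$. Then $A_2=\Gamma'+\lambda b$ has almost $\lambda$ times the curvature of $A_1$. We shall arrange that solutions have the form $(1-\chi)A_1+\chi A_2$. The model and the factor $\lambda$ are auxiliary unknowns.

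\begin{construction}\label{con7.1}
Fix an annulus as in Section~\ref{sec6}, a small $\tau>0$, a number $\lambda_*\in(0,1)$, and a continuous invariant function $\beta\colon\cA^q\to[0,1]$. Fix also a continuous $h\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1/2]$ and vanishes on $[1,\infty)$.

Let $\alpha_W(A)<\eps_2$ and $w=(\pi,t)\in\cP^0\oplus\R$. Let $\bar\pi=(\eta,\zeta)$ be the radial retraction of $\pi$ to the ball $\|\pi\|_\infty\le\eps_1$, and let $\lambda$ be the point of $[\lambda_*,1]$ nearest to $1-t$. Put
\[
 m=1-\chi+\lambda\chi,\qquad y=y_{\bar\pi},\qquad y'=\theta_\lambda y,\qquad
 \Delta=e^{-\zeta}\bigl(\Gamma(y')-\Gamma(y)\bigr)e^\zeta ,
\]
where $\Gamma(y)=\pol(\Pi_y\iota)^*\nabla^y$. Let $\pi^\sharp\in\cP$ minimize
\begin{equation}\label{eq7.1}
 \int_Wm^{1-q}|r_1|^q\,d\nu+|r_2|^q,\qquad
 (r_1,r_2)=\Phi(0)+(\chi\Delta,0)+D_{\bar\pi}\pi^\sharp .
\end{equation}
By Lemma~\ref{lem6.1}(iii) and uniform convexity, the minimizer is unique, depends continuously on $(A,w)$, and is bounded in $\cP$ in terms of $\lambda_*$. Set
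\[
 b=-r_1/m,\qquad v=\Delta+(\lambda-1)b,\qquad s=\|b\|_q+\rho(y),\qquad a=2\beta(A)\,h(\alpha_W(A)/\eps_2),
\]
and define
\begin{equation}\label{eq7.2}
 \begin{aligned}
 \mathbf w(A,w)&=\Bigl(\min(a,1)\,\pi^\sharp,\ \ (a-1)_+\,h(s/\tau)\,h(\|\pi^\sharp\|/\eps_1)\Bigr),\\
 \sigma(A,w)&=\min(a,1)\bigl(d\chi\wedge v-\chi(1-\chi)\,v\wedge v\bigr)^+ .
 \end{aligned}
\end{equation}
Both maps are set to zero when $\alpha_W(A)\ge\eps_2$.
\end{construction}

The maps $\mathbf w$ and $\sigma$ are equivariant and continuous on $\cA^q\times(\cP^0\oplus\R)$, with $\sigma$ taking values in $\cW^+$. The support of $\sigma$ lies in $\{4R\le|xz|\le5R\}$. The range of $\mathbf w$ over an $L^q$-bounded set of connections is precompact.

Suppose that $w=\mathbf w(A,w)$. If $t=0$, then $\lambda=1$ and $\sigma=0$. If $t>0$, we call the annulus \emph{active}. In that case
\begin{equation}\label{eq7.3}
 \beta(A)>\tfrac12,\qquad\alpha_W(A)<\eps_2,\qquad\pi=\bar\pi=\pi^\sharp,\qquad s<\tau,\qquad R^{2-4/p}\|\sigma\|_p\le C\mu(\tau).
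\end{equation}
The last bound does not depend on $\lambda_*$.

\begin{proposition}\label{prop7.2}
Consider a sequence of data as in Construction~\ref{con7.1}, with $\tau\to0$ and with arbitrary $\lambda_*$. Let $A\in\cA$ and $w$ satisfy $\beta(A)=1$ and $w=\mathbf w(A,w)$. Let $R^{\rm in}\le R/10$ and $R^{\rm out}\ge10R$ belong to $2^{\Z}R$. Suppose that on $\{R^{\rm in}/100\le|xz|\le100R^{\rm out}\}$ we have $F_A^+=\sigma(A,w)$ and $\|F_A\|_2\to0$. Suppose also that
\[
 c_{R^{\rm out}}(A)=o(\tau^2),\qquad c_{R^{\rm in}}(A)=o(\lambda_*^2\tau^2).
\]
Then the $L^2$ norm of $F_A$ on $\{5R^{\rm in}\le|xz|\le4R\}$ is $o(\lambda_*\tau)$.
\end{proposition}
\begin{proof}
Rescale so that $R=1$, and write $\chi_{\rm in},\chi_{\rm out}$ for the cutoffs at the two other radii. By~\eqref{eq7.3}, identity~\eqref{eq6.5} holds at all intermediate radii. By Proposition~\ref{prop3.4}, $\alpha_W(A)\to0$. So eventually $a=2$ and $\pi=\pi^\sharp$. We shall prove that
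\begin{equation}\label{eq7.4}
 s=o(\tau),\qquad\|\pi\|=o(1).
\end{equation}
By~\eqref{eq7.2}, this forces $t=1$ and $\lambda=\lambda_*$.

\emph{Step 1: the annulus is active.} Suppose that $t=0$ along a subsequence, so that $F_A^+=0$ on the region considered. Summing~\eqref{eq6.5} gives $\int(\chi_{\rm out}-\chi_{\rm in})|F_A|^2\,d\nu=o(\tau^2)$ and $c_R(A)=o(\tau^2)$. Hence $\|\Phi(0)\|\le C\alpha_W(A)=o(\tau)$. Since $m=1$ and $\Delta=0$, comparison with $0$ in~\eqref{eq7.1} shows that $r_1$, $r_2$ and $\pi^\sharp$ are $o(\tau)$. Thus $\bar\pi=\pi$, and $b=A-\Gamma_\pi$ and $f(y)=r_2$ are $o(\tau)$. By~\eqref{eq6.4}, $c_0(y)=o(\tau^2)$. This gives~\eqref{eq7.4} and so $t=1$, a contradiction. We may therefore use~\eqref{eq7.3}.

\emph{Step 2: the two connections.} Put $\Gamma=\Gamma_\pi$ and $\Gamma'=\Gamma+\Delta$. These are the connections of models with parameters $y$ and $y'$. By Lemma~\ref{lem6.1}(iii), $r_1=\Gamma+\chi\Delta-A$ and $r_2=f(y)$. In particular $\Phi(\pi)=o(1)$, so $\|\pi\|=o(1)$. Define $A_1=\Gamma+b$ and $A_2=\Gamma'+\lambda b$ on $W$. Then
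\[
 A=(1-\chi)A_1+\chi A_2,\qquad v=A_2-A_1 .
\]
Extend $A_1$ outward and $A_2$ inward by $A$, and let $F_1,F_2\in L^p_{\rm loc}$ be their curvatures. We have
\begin{align*}
 F_A&=(1-\chi)F_1+\chi F_2+d\chi\wedge v-\chi(1-\chi)\,v\wedge v,\\
 F_2-\lambda F_1&=(F_{\Gamma'}-\lambda F_\Gamma)+\lambda(\Delta\wedge b+b\wedge\Delta)+\lambda(\lambda-1)\,b\wedge b .
\end{align*}
Recall that $\|b\|_q<\tau$ and $\|\Delta\|_q=o(1)$. Divisibility of $F_y$ and Lemma~\ref{lem6.3} give $F_{\Gamma'}-\lambda F_\Gamma=o(\lambda\tau)$ in $L^\infty$. The equation $F_A^+=\sigma$ says that $(1-\chi)F_1^++\chi F_2^+=0$, that is, $mF_1^+=-\chi(F_2-\lambda F_1)^+$. Since $m\ge\lambda$, we obtain in $L^p(W)$
\begin{equation}\label{eq7.5}
 F_2-\lambda F_1=o(\lambda\tau),\qquad F_1^+=o(\tau),\qquad F_2^+=o(\lambda\tau).
\end{equation}

\emph{Step 3: the energy identity.} Put $c^{(k)}=c_R(A)+\cs(A_k,A)$ for $k=1,2$. Apply~\eqref{eq6.4} with each of the two models:
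\begin{equation}\label{eq7.6}
 \begin{aligned}
 c^{(1)}&=\cs(A_1,\Gamma)+c_0(y)+\Xi_y(f(y),f(y)),\\
 c^{(2)}&=\cs(A_2,\Gamma')+c_0(y')+\Xi_{y'}(f(y'),f(y')).
 \end{aligned}
\end{equation}
Compare corresponding terms by means of~\eqref{eq6.3}, \eqref{eq7.5} and Lemma~\ref{lem6.3}. This gives $\lambda^{-2}c^{(2)}-c^{(1)}=o(\tau^2)$. Since $A_1=A$ where $\chi=0$ and $A_2=A$ where $\chi=1$, Stokes' theorem and~\eqref{eq6.5} give
\begin{equation}\label{eq7.7}
 \begin{aligned}
 c_{R^{\rm out}}(A)-c^{(1)}&=\int(\chi_{\rm out}-\chi)\tr F_1^2,\\
 c^{(2)}-c_{R^{\rm in}}(A)&=\int(\chi-\chi_{\rm in})\tr F_2^2 .
 \end{aligned}
\end{equation}
Add the first identity to $\lambda^{-2}$ times the second, and use~\eqref{eq7.5} and $\lambda\ge\lambda_*$:
\begin{equation}\label{eq7.8}
 \int(\chi_{\rm out}-\chi)|F_1|^2\,d\nu+\lambda^{-2}\int(\chi-\chi_{\rm in})|F_2|^2\,d\nu=o(\tau^2).
\end{equation}
With~\eqref{eq7.5}, this shows that $\|F_1\|_2=o(\tau)$ on $\{1\le|xz|\le11\}$ and $\|F_2\|_2=o(\lambda\tau)$ on $\{1/2\le|xz|\le10\}$. Then~\eqref{eq7.7} gives $c^{(1)}=o(\tau^2)$.

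\emph{Step 4: $\alpha_W(A_1)=o(\tau)$.} Proposition~\ref{prop3.4} gives $\alpha_i(A_1)=o(\tau)$ if $|xx_i|\ge5$, and $\alpha_i(A_2)=o(\lambda\tau)$ otherwise. Let $a_1$ and $a_2$ be the connection forms of $A_1$ and $A_2$ on $\widehat U_i$, in the frames induced by $g_i^y$ and $g_i^{y'}$. These frames are uniformly $o(1)$-close. By~\eqref{eq6.2} and Lemma~\ref{lem6.3}, $\|a_1\|_q\le C\tau$ and $\|a_2-\lambda a_1\|_q=o(\lambda\tau)$. Now~\eqref{eq6.1} gives $\alpha_i(A_2)=\lambda\alpha_i(A_1)+o(\lambda\tau)$, which proves the claim.

\emph{Step 5: the model is accurate.} By Step~4 and Lemma~\ref{lem6.1}(i), $A_1$ has a model with error $o(\tau)$. Its error with respect to $A$ is $o(1)$. So it belongs to the family of $A$, with a parameter $\pi''=o(1)$, and
\[
 \Phi(\pi'')-\Phi(\pi)=(b,-f(y))+o(\tau).
\]
The derivative bounds of Lemma~\ref{lem6.1} give first $\|\pi''-\pi\|\le C\tau$, and then
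\[
 D_\pi(\pi''-\pi)=(b,-f(y))+o(\tau).
\]
Because $r_1=-mb$, the weight cancels in the Euler--Lagrange equation of~\eqref{eq7.1}. That equation reads
\[
 \int_W|b|^{q-2}\langle b,k_1\rangle\,d\nu=|f(y)|^{q-2}\langle f(y),k_2\rangle\qquad\text{for all }(k_1,k_2)\in\im D_\pi .
\]
Testing it with $D_\pi(\pi''-\pi)$ gives $\|b\|_q^q+|f(y)|^q=o(\tau^q)$. The first line of~\eqref{eq7.6} now yields $c_0(y)=o(\tau^2)$. This proves~\eqref{eq7.4}. Hence $\lambda=\lambda_*$, and the conclusion follows from~\eqref{eq7.8}.
\end{proof}

\subsection{The choice of scales}
Choose $\tau_j\to0$ with $\sum_j\mu(\tau_j)$ small. We shall have at most one active annulus with parameter $\tau_j$ for each $j$. By~\eqref{eq7.3} and~\eqref{eq5.1}, we can then arrange that the scale-invariant $L^p$ norms of all perturbations add up to at most $\eps_0/2$, and that every solution satisfies
\begin{equation}\label{eq7.9}
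 \|F_A^+\|_2\le\eps_0/8,\qquad\|F_A\|_2^2\le\tfrac72\kappa .
\end{equation}
Call $(y,r)$ \emph{heavy} if $\|F_A\|_{L^2(B(y,(L+2)r))}\ge\eps_0/2$. By bounded overlap there is $N$, independent of $r$, such that under~\eqref{eq7.9} at most $N$ points of an $r/2$-net are heavy.

We choose successively radii
\[
 R_j^+\gg R_j\gg R_j'\gg R_j^-\gg R_{j+1}^+
\]
and numbers $\lambda_j\in(0,1)$. Here $\gg$ means that the ratio exceeds a large constant depending only on $X$. We require the following for every center $x$ and every connection satisfying~\eqref{eq7.9}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $F_A^+=0$ on $\{5R_j<|xz|\le R_j^+\}$, then $|c_{R^{\rm out}}(A)|\le\tau_j^2/j$ for some $R^{\rm out}\in2^\Z R_j\cap[10R_j,R_j^+/100]$.
\item Every loop in $\{R_j/(10\Lambda)<|xz|<R_j/\Lambda\}$ is null-homotopic in $B(x,R_j)\setminus B(x,R_j')$.
\item If $F_A^+=0$ and $\|F_A\|_2\le\lambda_j$ on $\{R_j'/2\le|xz|\le2R_j\}$, then $\{R_j/(8\Lambda)<|xz|<R_j/(2\Lambda)\}$ carries a frame whose connection form has $L^4$ norm at most $1/j$.
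\item If $F_A^+=0$ on $\{R_j^-\le|xz|\le R_j\}$, then $|c_{R^{\rm in}}(A)|\le\lambda_j^2\tau_j^2/j$ for some $R^{\rm in}\in2^\Z R_j\cap[100R_j^-,R_j'/10]$.
\end{enumerate}
Conditions (a) and (d) hold once the intervals are long enough, by the pigeonhole principle for the energy and the last assertion of Lemma~\ref{lem6.2}.

Condition (b) is where we use that $X$ is a manifold and not only a homology manifold. Cover $X$ by interiors of closed coordinate balls of diameter less than $R_j/(20\Lambda)$. Take $R_j'$ so small that every ball of this radius lies in one of these interiors. A loop as in (b) contracts in $B(x,R_j)$. Removing the interior of a coordinate ball does not change the fundamental group of this open set, so the contraction can avoid $B(x,R_j')$.

After $R_j'$ is fixed, (c) holds for small $\lambda_j$, by Proposition~\ref{prop3.4} and Lemma~\ref{lem3.3} with $r=R_j'/(2L)$.

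It remains to select the centers continuously. Group the indices $j$ into consecutive \emph{stages} of $N+1$ indices. After the last index $j$ of stage $k$, insert a radius $r_k$ with $R_j^-\gg r_k\gg R_{j+1}^+$, and fix an ordered $r_k/2$-net $N_k$ of $X$. Divide $[1,2]$ into $N+1$ intervals, one for each index $j$ of the stage. Let $\vartheta_j$ be continuous and nondecreasing, equal to $0$ to the left of the $j$th interval and to $1$ to its right. For $y\in N_k$ put
\[
 \beta_{j,y}(A)=\Bigl(\vartheta_j(\alpha_A(y,r_k))-\max_{y'<y}\vartheta_j(\alpha_A(y',r_k))\Bigr)_+ ,
\]
where an empty maximum is zero. These are the increments of a running maximum, so $\sum_y\beta_{j,y}\le1$. Moreover, $\beta_{j,y}(A)>0$ implies $\alpha_A(y,r_k)>1$.

Apply Construction~\ref{con7.1} for each pair $(j,y)$, with center $y$, radius $R_j$ and data $\tau_j,\lambda_j,\beta_{j,y}$. Let $\cY$ be the $c_0$-sum of the spaces $\cP^0\oplus\R$. Put $\mathbf w=(\mathbf w_{j,y})$, $\sigma=\sum\sigma_{j,y}$, and
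\[
 \mathcal K(A,w)=\bigl(\sigma(A,\mathbf w(A,w)),\ \mathbf w(A,w)\bigr).
\]
On an $L^q$-bounded set of connections only finitely many terms are nonzero. So $\mathcal K$ has the continuity and compactness properties required in Section~\ref{sec5}. We start with $R_1^+$ so small that $\mathcal K=0$ for $\|A-A_*\|_q\le1$, and that $F_{A_*}$ has $L^2$ norm less than $\eps_0/4$ on every ball of radius $R_1^+$. The equations defining $\mathcal M$ are
\begin{equation}\label{eq7.10}
 F_A^+=\sigma(A,w),\qquad w=\mathbf w(A,w).
\end{equation}
By~\eqref{eq7.3}, a solution has at most one active annulus for each $j$. Hence it satisfies~\eqref{eq7.9}.

\subsection{Compactness}
\begin{lemma}\label{lem7.3}
For a solution of~\eqref{eq7.10}, if $\alpha_A(y,r_k)>1$, then $(y,r_k)$ is heavy.
\end{lemma}
\begin{proof}
For a fixed solution the statement is vacuous for large $k$, so we use downward induction. Suppose that $B(y,Lr_k)$ meets the support of no perturbation from a later stage. Then $r_k^{2-4/p}\|F_A^+\|_p\le\eps_0/2$ on this ball, and Proposition~\ref{prop3.4} gives the claim. Otherwise an active annulus of a stage $k'>k$ has its center $y'$ in $B(y,(L+1)r_k)$. By induction $(y',r_{k'})$ is heavy, and then so is $(y,r_k)$.
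\end{proof}

\begin{proposition}\label{prop7.4}
The moduli space $\mathcal M$ of~\eqref{eq7.10} is compact.
\end{proposition}
\begin{proof}
Let $(A^n,w^n)$ be a sequence of solutions. We pass to subsequences freely.

\emph{Case 1: for some $k$ and infinitely many $n$, $\alpha_{A^n}(y,r_k)\le2$ for all $y\in N_k$.} Choose frames $g_y^n$ on the balls $B(y,r_k)$ with bounded connection forms. Their transition functions are bounded in $W^{1,q}$, so we may assume that they converge locally uniformly. For a fixed large $n_0$ and a partition of unity $\{\phi_y\}$, the gauge transformations $\pol(\sum\phi_y\,g_y^n(g_y^{n_0})^*)$ make $A^n$ bounded in $L^q$. Only finitely many annuli can then be active. So $F_{A^n}^+$ is bounded in $L^p$, and $A^n$ is bounded in $\cW^1$ by~\eqref{eq3.1}.

Let $A$ be a weak limit, and put $a^n=A^n-A$. The sections $Ga^n$ are bounded in $\cW^0$ and tend to zero uniformly. The gauge transformation $\exp(Ga^n)$ replaces $a^n$ by $(1-d_AG)a^n+o(1)$, which tends to zero in $L^q$. By the compactness of $\mathcal K$, we may now assume that $w^n$ and $F^+_{A^n}$ converge. Then~\eqref{eq3.1} gives convergence of $A^n$ in $\cW^1$.

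\emph{Case 2: for every $k$ and all large $n$, some $y\in N_k$ has $\alpha_{A^n}(y,r_k)>2$.} We show that this cannot happen. By Lemma~\ref{lem7.3}, at most $N$ of the numbers $\alpha_{A^n}(y,r_k)$, $y\in N_k$, exceed $1$. So one of the $N+1$ intervals contains none of them in its interior. For the corresponding index $j$, some $\beta_{j,y}(A^n)$ equals $1$. By a diagonal argument, for each $k$ we can fix $j=j(k)$ and $y_k$ such that $\beta_{j,y_k}(A^n)=1$ for all large $n$.

Let $\nu_\infty$ be a weak limit of the measures $|F_{A^n}|^2\nu$. It gives mass at least $\eps_0^2/4$ to each ball $\overline B(y_k,(L+2)r_k)$. Along a subsequence $y_k\to x_\infty$. Since $\nu_\infty(B(x_\infty,t)\setminus\{x_\infty\})\to0$ as $t\to0$, these balls eventually contain $x_\infty$. For the same reason, the closed annuli
\[
 \Omega_k=\{z:R_j^-/2\le|y_kz|\le2R_j^+\}
\]
satisfy $\nu_\infty(\Omega_k)\to0$. We can therefore choose $A=A^{n(k)}$ with $\beta_{j,y_k}(A)=1$ and $\|F_A\|_{L^2(\Omega_k)}\to0$ as $k\to\infty$.

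For large $k$, no other perturbation meets the neck $\{R_j^-\le|y_kz|\le R_j^+\}$. An active annulus with a later index has a heavy center. If its perturbation met the neck, the corresponding ball would lie in $\Omega_k$, which is impossible. Suppose that the perturbation of an active annulus $W$ with an earlier index met the neck. Then $B(y_k,r_k)$ would lie in one of the balls $U_i$ of $W$. This would give $\alpha_A(y_k,r_k)\le\alpha_W(A)<\eps_2<1$, contrary to $\beta_{j,y_k}(A)=1$.

By (a) and (d), Proposition~\ref{prop7.2} applies. It shows that $\|F_A\|_2\le\lambda_j$ on $\{R_j'/2\le|y_kz|\le2R_j\}$ for large $k$. By (c), the annulus $U=\{R_j/(8\Lambda)<|y_kz|<R_j/(2\Lambda)\}$ carries a frame whose connection form satisfies $\|a\|_4\le1/j$.

Use this frame to extend $V$ from $B(y_k,R_j/(2\Lambda))$ to a bundle $V'$ on $X$ that is trivial outside. Cut off $a$ across $U$ by a function whose differential is bounded in $L^4$. The resulting connection on $V'$ equals $A$ on $D=\overline B(y_k,R_j/(8\Lambda))$, and its curvature is $o(1)$ in $L^2(X\setminus D)$.

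The class $w_2(V')$ has compact support in a ball that contracts in $X$, so it vanishes by Poincar\'e duality. Thus $V'$ lifts to $SU(2)$, and $p_1(V')[X]\in4\Z$. By~\eqref{eq3.2},
\[
 \int_D\tr F_A^2\in4\kappa\Z+o(1).
\]
On the other hand, $(y_k,r_k)$ is heavy, so~\eqref{eq7.9} gives
\[
 \frac{\eps_0^2}{8}\le\int_D\tr F_A^2\le\frac72\kappa .
\]
For large $k$ these two statements are incompatible.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Theorem~\textup{\ref{thm1.2}}]
Suppose that $X$ has a metric as in the statement, and form the system~\eqref{eq7.10}. Let $(A,w)$ be a solution with $A$ reducible. By Lemma~\ref{lem5.1}, \eqref{eq7.9} and the choice of $R_1^+$, no pair $(y,r_k)$ is heavy. By Lemma~\ref{lem7.3}, all $\beta_{j,y}(A)$ vanish. Hence $w=0$ and $F_A^+=0$, so $[A,w]=[A_*,0]$. Proposition~\ref{prop5.2} now says that $\mathcal M$ is not compact. This contradicts Proposition~\ref{prop7.4}.
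\end{proof}

\section{Open questions}\label{sec8}

\subsection{Other dimensions of regularity}
The conformal invariance of $\|F_A\|_2$ is used throughout, so the proof is tied to Hausdorff dimension four.

\begin{question}
Does the $E_8$ manifold admit a compatible Ahlfors $Q$-regular, linearly locally contractible metric for some $Q>4$?
\end{question}

\subsection{Other obstructions to smoothing}
The bound $|e\cdot e|\le3$ keeps the energy below that of one instanton. Theorem~\ref{thm1.2} therefore does not give the full diagonalization theorem of~\cite{D1983}. For example, it says nothing about the Leech lattice.

\begin{question}
Let a closed oriented $4$-manifold carry a compatible Ahlfors $4$-regular, linearly locally contractible metric. If its intersection form is definite, must it be diagonalizable? Must the manifold be smoothable?
\end{question}

\begin{thebibliography}{99}

\bibitem{AK2000}
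L. Ambrosio and B. Kirchheim,
Currents in metric spaces,
\emph{Acta Math.} \textbf{185} (2000), 1--80.

\bibitem{AHS1978}
M. F. Atiyah, N. J. Hitchin, and I. M. Singer,
Self-duality in four-dimensional Riemannian geometry,
\emph{Proc. Roy. Soc. London Ser. A} \textbf{362} (1978), 425--461.

\bibitem{BMW2025}
G. Basso, D. Marti, and S. Wenger,
Geometric and analytic structures on metric spaces homeomorphic to a manifold,
\emph{Duke Math. J.} \textbf{174} (2025), 1723--1773.

\bibitem{Da2020}
A. Daemi,
Chern--Simons functional and the homology cobordism group,
\emph{Duke Math. J.} \textbf{169} (2020), 2827--2886.

\bibitem{DPT2026}
G. C. David, P. Pankka, and J. T. Tyson,
The Heinonen--Semmes problems after thirty years,
\emph{Conform. Geom. Dyn.} \textbf{30} (2026), 86--134.

\bibitem{D1983}
S. K. Donaldson,
An application of gauge theory to four-dimensional topology,
\emph{J. Differential Geom.} \textbf{18} (1983), 279--315.

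\bibitem{DK1990}
S. K. Donaldson and P. B. Kronheimer,
\emph{The Geometry of Four-Manifolds},
Oxford University Press, New York, 1990.

\bibitem{DS1989}
S. K. Donaldson and D. P. Sullivan,
Quasiconformal $4$-manifolds,
\emph{Acta Math.} \textbf{163} (1989), 181--252.

\bibitem{DM1996}
L. van den Dries and C. Miller,
Geometric categories and o-minimal structures,
\emph{Duke Math. J.} \textbf{84} (1996), 497--540.

\bibitem{Fe1969}
H. Federer,
\emph{Geometric Measure Theory},
Springer-Verlag, New York, 1969.

\bibitem{FS1984}
R. Fintushel and R. J. Stern,
$SO(3)$-connections and the topology of $4$-manifolds,
\emph{J. Differential Geom.} \textbf{20} (1984), 523--539.

\bibitem{Fr1982}
M. H. Freedman,
The topology of four-dimensional manifolds,
\emph{J. Differential Geom.} \textbf{17} (1982), 357--453.

\bibitem{GW2016}
C.-Y. Guo and M. Williams,
Geometric function theory: the art of pullback factorization,
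\emph{arXiv:1611.02478} (2016).

\bibitem{GW2017}
C.-Y. Guo and M. Williams,
Porosity of the branch set of discrete open mappings with controlled linear dilatation,
\emph{arXiv:1509.02638v2} (2017).

\bibitem{H2001}
J. Heinonen,
\emph{Lectures on Analysis on Metric Spaces},
Springer-Verlag, New York, 2001.

\bibitem{HS1997}
J. Heinonen and S. Semmes,
Thirty-three yes or no questions about mappings, measures, and metrics,
\emph{Conform. Geom. Dyn.} \textbf{1} (1997), 1--12.

\bibitem{HSu2002}
J. Heinonen and D. Sullivan,
On the locally branched Euclidean metric gauge,
\emph{Duke Math. J.} \textbf{114} (2002), 15--41.

\bibitem{K1998}
K. Kurdyka,
On gradients of functions definable in o-minimal structures,
\emph{Ann. Inst. Fourier (Grenoble)} \textbf{48} (1998), 769--783.

\bibitem{LR2015}
E. Le Donne and T. Rajala,
Assouad dimension, Nagata dimension, and uniformly close metric tangents,
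\emph{Indiana Univ. Math. J.} \textbf{64} (2015), 21--54.

\bibitem{NST2024}
Y. Nozaki, K. Sato, and M. Taniguchi,
Filtered instanton Floer homology and the homology cobordism group,
\emph{J. Eur. Math. Soc.} \textbf{26} (2024), 4699--4761.

\bibitem{PZ2019}
R. Piergallini and D. Zuddas,
On branched covering representation of $4$-manifolds,
\emph{J. Lond. Math. Soc. (2)} \textbf{100} (2019), 1--16.

\bibitem{S1996}
S. Semmes,
Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincar\'e inequalities,
\emph{Selecta Math. (N.S.)} \textbf{2} (1996), 155--295.

\bibitem{S1996b}
S. Semmes,
Good metric spaces without good parameterizations,
\emph{Rev. Mat. Iberoamericana} \textbf{12} (1996), 187--275.

\bibitem{Su1979}
D. Sullivan,
Hyperbolic geometry and homeomorphisms,
in \emph{Geometric Topology (Athens, Ga., 1977)}, Academic Press, New York, 1979, 543--555.

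\bibitem{T1982}
C. H. Taubes,
Self-dual Yang--Mills connections on non-self-dual $4$-manifolds,
\emph{J. Differential Geom.} \textbf{17} (1982), 139--170.

\bibitem{T1987}
C. H. Taubes,
Gauge theory on asymptotically periodic $4$-manifolds,
\emph{J. Differential Geom.} \textbf{25} (1987), 363--430.

\bibitem{U1982}
K. K. Uhlenbeck,
Connections with $L^p$ bounds on curvature,
\emph{Comm. Math. Phys.} \textbf{83} (1982), 31--42.

\bibitem{ZG2005}
A. Zatorska-Goldstein,
Very weak solutions of nonlinear subelliptic equations,
\emph{Ann. Acad. Sci. Fenn. Math.} \textbf{30} (2005), 407--436.

\bibitem{Z2026}
D. Zhong,
Pullback metrics and homological obstructions to BLD remetrization of branched covers,
\emph{arXiv:2610.01087} (2026).

\end{thebibliography}
\end{document}
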